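\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{definition}{Definition}
\newtheorem{assert}{Assertion}
\newenvironment{argument}{\par\noindent{\bf Argument}\hspace{5pt}}{\hfill$\square$\par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}
\title{The Einstein group is not a uniform limit\\ of unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
I prove that the diffeomorphism group of a manifold of dimension at least two
is not an operator-norm limit of finite-dimensional unitary groups.
If unitary matrices obey a suitable finite part of its multiplication table to
within $\delta$, then a given element of its compactly supported identity
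component acts within $C\delta$ of the unit matrix, with $C$ independent of the
size of the matrices. The same holds up to phases.
The obstruction already lies in a finitely generated group of smooth
diffeomorphisms of a disc. That group is not MF, although it has no
non-trivial Kazhdan subgroup. The cause is that a baker's map can copy a
diffeomorphism into $N$ places in $O(\log N)$ steps.
\end{abstract}

\section{Strategy}

Finkelstein 2006 proposed a finite-dimensional quantum gravity, built from
several levels of fermions, whose unitary group is to have the Einstein group
of diffeomorphisms as a singular limit. His argument was heuristic, and he left
the topology of the limit unspecified.

The topology decides the matter. If convergence is required only state by
state, such limits are easy to construct (\S\ref{sub:strong}). But then, at each
finite stage, covariance may fail completely on some states. A theory that is
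finite in earnest should be nearly covariant on all of its states at once.

I show that no finite-dimensional Hilbert space achieves this, for space-time,
for space, or even for a surface. No continuity, locality, statistics or
dynamics is assumed. Every Argument below is a full proof.

\subsection{Uniform flexing}

Following Segal 1951, Finkelstein replaces a singular algebra by a nearby
simple one, and he calls this flexing. I borrow the word for groups.
For operators, $\|\cdot\|$ is the operator norm.

\begin{definition}
A {\bf uniform flex}, or asymptotic representation, of a group $\Gamma$ is a
sequence of maps $\rho_n:\Gamma\to \mathrm U(V_n)$, where the $V_n$ are
finite-dimensional Hilbert spaces, such that
\[
\|\rho_n(gh)-\rho_n(g)\rho_n(h)\|\to0\qquad\text{for all } g,h\in\Gamma .
\]
It {\bf loses} $g$ if $\|\rho_n(g)-1\|\to0$. A countable group is {\bf MF} if it
has a uniform flex with $\liminf\|\rho_n(g)-1\|>0$ for every $g\ne1$.
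\end{definition}

Let $M$ be a connected smooth manifold without boundary. Write $G(M)$ for the
group of $C^\infty$ diffeomorphisms joined to the identity by a compactly
supported isotopy. For closed $M$ this is the identity component of the
Einstein group.

\begin{assert}[Main result]\label{main}
Let $\dim M\ge2$.
\begin{enumerate}
\item[(a)] $G(M)$ has a finitely generated subgroup, supported in a ball, that
is not MF.
\item[(b)] For each $g\in G(M)$ there are a finite set $F\subset G(M)$ and a
constant $C$ such that
\begin{equation}\label{eq:main}
\|\rho(g)-1\|\le C\max_{a,b\in F}\|\rho(ab)-\rho(a)\rho(b)\|
\end{equation}
for every finite-dimensional Hilbert space $V$ and every map
$\rho:G(M)\to\mathrm U(V)$. In particular, every uniform flex of $G(M)$ loses
every element.
\item[(c)] Statement (b) remains true when the distance $\|U-U'\|$ is replaced on
both sides by the projective distance $\min_{|z|=1}\|U-zU'\|$.
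\end{enumerate}
\end{assert}

\subsection{Background}

Infinite matrices accommodate diffeomorphisms without trouble, as in Hanada,
Kawai and Kimura 2005. Finite matrices succeed for Hamiltonian diffeomorphisms.
Bordemann, Meinrenken and Schlichenmaier 1994 treated the Poisson algebra, and
Charles and Polterovich 2020 treated the group. On a closed oriented surface of
genus at least two, for example, the latter authors obtain a uniform flex of the
Hamiltonian group, with errors $O(1/n)$, that loses no element $g\neq1$.
Assertion~\ref{main} shows that on the same surface nothing of this survives
when all diffeomorphisms are admitted.

Groups that are not MF have been known only since 2026. Eckhardt 2026 gave
wreath-product examples. Fournier-Facio, in the appendix to Sauer and Schesler
2026, showed that the Brin--Thompson groups $nV$ are examples for large $n$.
These arguments conjugate a subgroup with Kazhdan's property (T) into itself, a
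device that also underlies OpenAI's non-sofic group (see Thom 2026). I take my
overall plan from that work: compress a subgroup, use finiteness of matrices to
show that it gains no invariant vectors, and apply this to the adjoint action
with a rescaled Hilbert--Schmidt norm.

The hypothesis of those arguments fails here. By the stability theorem of
Thurston 1974b, every non-trivial finitely generated subgroup of $G(\R^d)$ maps
onto $\mathbb Z$, so none has property (T). Three steps take its place:
\begin{enumerate}
\item a condition on word lengths, which I call copying, and which yields an
operator inequality in every unitary representation;
\item a count of states that uses this inequality and assumes no spectral gap;
\item a group of smooth diffeomorphisms of the plane that meets the condition.
\end{enumerate}
Older tools are credited where they are used.

\subsection{Outline}

In \S\ref{sec:copy} I define copying and derive the inequality.
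In \S\ref{sec:count} I count states and find an element that every uniform flex
loses. In \S\ref{sec:plane} I construct the group in the plane, and in
\S\ref{sec:all} I prove Assertion~\ref{main}. The Appendix recalls ultraproducts.

\section{Copying}\label{sec:copy}

\subsection{Copiers}

I write $[a,b]=aba^{-1}b^{-1}$.

\begin{definition}\label{def:copier}
Let $\Gamma$ be a group, $H$ a subgroup generated by a finite non-empty set $S$,
and $\sigma\in\Gamma$. Put $K=\sigma H\sigma^{-1}$. The pair $(H,\sigma)$ is a
{\bf copier} if $K\subset[H,H]$ and if, for a sequence of integers $N\to\infty$,
there are elements $u_1,\dots,u_N\in H$ and $d_g\in H$ $(g\in S)$ with these
properties.
\begin{enumerate}
\item The subgroups $K_j=u_jKu_j^{-1}$ commute with one another.
\item With $g_j=u_j\sigma g\sigma^{-1}u_j^{-1}$, the element $g_j^{-1}d_g$
commutes with every element of $K_j$, for all $j$ and all $g\in S$.
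\item The $d_g$ have word length at most $L_N$ in $S$, where $L_N^2/N\to0$.
\end{enumerate}
\end{definition}

So one short word $d_g$ performs $g$ in all $N$ copies at once. What it does
elsewhere is irrelevant.

Fix a copier for \S\S\ref{sec:copy}--\ref{sec:count}, and put
\[
S^\flat=\sigma^2S\sigma^{-2},\qquad H^\flat=\sigma^2H\sigma^{-2}.
\]
Then $H^\flat\subset[K,K]\subset H$. Choose $\ell$ so that each element of
$S^\flat$ is a word of length at most $\ell$ in $\sigma S\sigma^{-1}$, and also a
word of length at most $\ell$ in $S$.

\subsection{Almost fixed points}

A cocycle for a unitary representation $\pi$ of $H$ is a vector-valued function
$b$ with $b(gh)=b(g)+\pi(g)b(h)$. It defines an action by affine isometries,
$g\cdot v=\pi(g)v+b(g)$.

\begin{assert}\label{cocycle}
For every such action of $H$,
$\;\inf_v\max_{g\in S^\flat}\|g\cdot v-v\|=0$.
\end{assert}

The splitting of a cocycle over commuting subgroups that I use comes from
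Shalom 2000; see also Bader, Rosendal and Sauer 2014.

\medskip
\begin{argument}
Scale $b$ so that $\|b(g)\|\le1$ for $g\in S$. Then $\|b(d_g)\|\le L_N$.

Let $Z_j$ be the centralizer of $K_j$ in $H$. Let $P_j$ and $R_j$ be the
orthogonal projections onto the vectors fixed by $\pi(Z_j)$ and by $\pi(K_j)$.
Both commute with $\pi(Z_j)$ and $\pi(K_j)$, and hence with each other. Put
$Q_j=P_j(1-R_j)$. For $i\ne j$ we have $K_j\subset Z_i$, so
$Q_i\le P_i\le R_j$. Thus the projections $Q_1,\dots,Q_N$ are mutually
orthogonal.

For $k\in K_j$ and $z\in Z_j$, the equality $b(kz)=b(zk)$ reads
\begin{equation}\label{eq:comm}
(\pi(k)-1)\,b(z)=(\pi(z)-1)\,b(k).
\end{equation}
The projection $Q_j$ annihilates the right side. Hence $Q_jb(z)$ is fixed by
$\pi(K_j)$, and so it is zero. Since $d_g\in g_jZ_j$, it follows that
$Q_jb(d_g)=Q_jb(g_j)$. By orthogonality,
\[
\sum_{j=1}^N\sum_{g\in S}\|Q_jb(g_j)\|^2\le\sum_{g\in S}\|b(d_g)\|^2\le|S|L_N^2 .
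\]
Choose $j$ such that $\|Q_jb(g_j)\|\le\epsilon_N:=L_N\sqrt{|S|/N}$ for all
$g\in S$.

On $K_j$, the function $Q_jb$ is a cocycle, while $P_jR_jb$ is an additive
homomorphism and so vanishes on $[K_j,K_j]$. Therefore
\[
\|P_jb(k)\|=\|Q_jb(k)\|\le\ell\epsilon_N
\qquad(k\in u_jS^\flat u_j^{-1}).
\]
By the mean ergodic theorem, a finite convex combination
$T=\sum_{z\in Z_j}p_z\pi(z)$ approximates $P_j$ to within $1/N$ on these finitely
many vectors $b(k)$. Put $v=\sum p_zb(z)$. By (\ref{eq:comm}),
$k\cdot v-v=Tb(k)$. Hence each element of $S^\flat$ moves the point
$u_j^{-1}\cdot v$ by at most $\ell\epsilon_N+1/N$. Let $N\to\infty$.
\end{argument}

\subsection{Smoothing}

In any unitary representation $\pi$ of $H$, define the Laplacian
\begin{equation}\label{eq:lap}
\Delta=\frac1{4|S|}\sum_{g\in S}(1-\pi(g))^\dagger(1-\pi(g)),
\end{equation}
and define $\Delta^\flat$ in the same way from $S^\flat$. Both lie between $0$
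and $1$. Their kernels are the spaces $\Fix H$ and $\Fix H^\flat$ of invariant
vectors. The triangle inequality gives
\begin{equation}\label{eq:crude}
\Delta^\flat\le\Lambda\Delta,\qquad\Lambda=\ell^2|S|.
\end{equation}
A fixed amount of smoothing turns this large constant into a small one.

\begin{assert}\label{smooth}
There is an integer $m\geq1$ such that, in every unitary representation of $H$,
\begin{equation}\label{eq:smooth}
(1-\Delta^\flat)^m\,\Delta^\flat\,(1-\Delta^\flat)^m\le\tfrac12\Delta .
\end{equation}
\end{assert}

\begin{argument}
Suppose that for each $m$ some vector $\xi_m$ in some representation $\pi_m$
violates (\ref{eq:smooth}). By (\ref{eq:crude}), $\Delta\xi_m\ne0$. So we may
normalize $\xi_m$ to have
\[
\|\Delta^{1/2}\xi_m\|=1,\qquad
\|(\Delta^\flat)^{1/2}(1-\Delta^\flat)^m\xi_m\|>1/\sqrt2 .
\]
For each $g\in H$ the sequence $(\pi_m(g)-1)\xi_m$ is bounded. Its class $b(g)$
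is a cocycle for the ultraproduct of the $\pi_m$ along an ultrafilter $\omega$.
Assertion~\ref{cocycle} supplies a bounded sequence $v_m$ with
$\lim_\omega\|(\Delta^\flat)^{1/2}(\xi_m+v_m)\|<1/2$. Since
$x(1-x)^{2m}\le1/(2m+1)$ on $[0,1]$,
\[
\|(\Delta^\flat)^{1/2}(1-\Delta^\flat)^m\xi_m\|
\le\|(\Delta^\flat)^{1/2}(\xi_m+v_m)\|+\frac{\|v_m\|}{\sqrt{2m+1}} .
\]
The right side has $\omega$-limit less than $1/2$, a contradiction.
\end{argument}

\section{Counting states}\label{sec:count}

\subsection{No new invariants}

Finite dimension enters now. In a uniform flex the two Laplacians are nearly
conjugate, which leaves no room for $\Delta^\flat$ to have an extra low-lying
state.

\begin{assert}\label{fix}
In the ultraproduct of any uniform flex of $\Gamma$, $\;\Fix H^\flat=\Fix H$.
\end{assert}

\begin{argument}
Certainly $\Fix H\subset\Fix H^\flat$. Suppose that $\eta=[\eta_n]$, with
$\|\eta_n\|=1$, lies in $\Fix H^\flat$ and is orthogonal to $\Fix H$.

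Define $\Delta_n$ and $\Delta_n^\flat$ on $V_n$ as in (\ref{eq:lap}), with
$\rho_n$ in place of $\pi$, and put $T_n=(1-\Delta_n^\flat)^m$. These operators
obey (\ref{eq:crude}) and (\ref{eq:smooth}) up to errors $o(1)$ along $\omega$
(Appendix).

For $\lambda>0$ let $f_\lambda$ be a continuous function with values in $[0,1]$,
equal to $1$ on $[0,\lambda]$ and to $0$ beyond $2\lambda$. Since
$\eta\perp\ker\Delta$, we have $f_\lambda(\Delta)\eta\to0$ as $\lambda\to0$. Fix
$\lambda$ so small that
\[
\|f_\lambda(\Delta)\eta\|<\tfrac1{20},\qquad m\sqrt{\Lambda\lambda}<\tfrac1{20}.
\]
Let $W_n\subset V_n$ be the spectral subspace of $\Delta_n$ for $[0,\lambda]$.
For $\omega$-almost all $n$, the projection of $\eta_n$ on $W_n$ has norm less
than $1/20$. Also, because $1-(1-x)^m\le m\sqrt x$ on $[0,1]$,
\[
\|(1-T_n)\xi\|\le m\|(\Delta^\flat_n)^{1/2}\xi\|\le\tfrac1{20}\|\xi\|
\qquad(\xi\in W_n).
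\]

Take $\xi\in W_n$ and $z\in\mathbb C$ with $\|\xi\|^2+|z|^2=1$, and put
$\zeta=T_n\xi+z\eta_n$. Then
\[
\|\zeta\|\ge\sqrt{\tfrac{19}{20}}-\tfrac1{20}>\tfrac9{10},
\qquad
\|(\Delta^\flat_n)^{1/2}\zeta\|\le\sqrt{\lambda/2}+o(1),
\]
uniformly in $(\xi,z)$. The second estimate uses (\ref{eq:smooth}) and
$\Delta^\flat\eta=0$. So $T_nW_n+\mathbb C\eta_n$ has dimension $\dim W_n+1$, and
the expectation of $\Delta_n^\flat$ in its unit vectors is at most
$\frac{50}{81}\lambda+o(1)$.

But $\|\Delta_n^\flat-\rho_n(\sigma^2)\Delta_n\rho_n(\sigma^2)^\dagger\|\to0$.
Hence, for $\omega$-almost all $n$, the expectation of $\Delta_n$ is less than
$\lambda$ throughout a subspace of dimension $\dim W_n+1$. That subspace contains
a unit vector orthogonal to $W_n$, in which the expectation exceeds $\lambda$.
This is a contradiction.
\end{argument}

\subsection{A lost element}

The next step converts this statement about vectors into one about operator
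norms.

\begin{assert}\label{lost}
Let $(H,\sigma)$ be a copier in $\Gamma$. Suppose that $c,t\in\Gamma$ and
$h\in H$ satisfy
\begin{equation}\label{eq:ct}
tct^{-1}=c^2,\qquad [c,H^\flat]=1,\qquad [c,hth^{-1}]=1 .
\end{equation}
Then every uniform flex of $\Gamma$ loses $c$.
\end{assert}

\begin{argument}
Put $U_n=\rho_n(c)$. If $c$ is not lost, pass to a subsequence on which
$\|U_n-1\|>\theta$, for some $0<\theta\le1$. Let $r_n(\tau)$ count the
eigenvalues $z$ of $U_n$ with $|z-1|>\tau$, with multiplicity, and put
$r_n=r_n(\theta)\ge1$.

On the unit circle,
\begin{equation}\label{eq:root3}
|z^2-1|\ge\sqrt3\,|z-1|\qquad\text{when } |z-1|\le1 .
\end{equation}
Fix $0<\tau\le1$. Each eigenvalue with $2\tau/3<|z-1|\le\tau$ gives a singular
value of $U_n^2-1$ greater than $2\tau/\sqrt3$. Now $U_n^2-1$ is within $o(1)$ of
a unitary conjugate of $U_n-1$. By Weyl's inequality it has, for large $n$, at
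most $r_n(\tau)$ such singular values. Thus $r_n(2\tau/3)\le2r_n(\tau)$. Three
applications give
\[
r_n(\theta/3)\le8r_n\qquad\text{for large } n.
\]

Let $\chi:[0,2]\to[0,1]$ be continuous, equal to $0$ on $[0,2\theta/3]$ and to
$1$ on $[\theta,2]$. Put $\Phi(z)=(z-1)\chi(|z-1|)$. Both $\Phi(z)$ and
$\Phi(z^2)$ vanish when $|z-1|\le\theta/3$. So $\Phi(U_n)$ and $\Phi(U_n^2)$ have
rank at most $8r_n$.

The adjoint actions $\Ad\rho_n$ form a uniform flex on the spaces
$\operatorname{End}V_n$, taken with the unnormalized Hilbert--Schmidt norm. Let
$\pi$ be their ultraproduct. By the rank bound, it contains the vectors
\[
\eta_k=\bigl[\,r_n^{-1/2}\,\Phi(U_n^k)\,\bigr],\qquad k=1,2 .
\]
Suppose that $gcg^{-1}=c^k$ with $k=1$ or $2$. The matrix
$\rho_n(g)\Phi(U_n)\rho_n(g)^\dagger-\Phi(U_n^k)$ has rank at most $16r_n$. Its
operator norm tends to zero, as one sees by approximating $\Phi$ by trigonometric
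polynomials. Its Hilbert--Schmidt norm is therefore $o(\sqrt{r_n})$, and
$\pi(g)\eta_1=\eta_k$.

In particular, $\eta_1$ is fixed by $H^\flat$ and by $hth^{-1}$. By
Assertion~\ref{fix} it is fixed by $h$, and therefore by $t$. So
$\eta_2=\eta_1$.

On the other hand, let $|z-1|\ge\theta$. The equality $\Phi(z^2)=\Phi(z)$ would
mean $(z+1)\chi(|z^2-1|)=1$. This makes $z+1$ real and positive, which forces
$z=1$. By compactness, $|\Phi(z^2)-\Phi(z)|\ge\kappa$ on this arc, for some
$\kappa>0$. The arc contains at least $r_n$ eigenvalues of $U_n$, so
$\|\eta_2-\eta_1\|\ge\kappa$. This is a contradiction.
\end{argument}

\section{Covariance in the plane}\label{sec:plane}

I now construct a copier. I shall often use the fact that a diffeomorphism equal
to the identity on $\supp\nu$ commutes with $\nu$. Consequently, two
diffeomorphisms that agree on $\supp\nu$ conjugate $\nu$ in the same way.

\subsection{Elementary maps}

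For a diffeomorphism $a$ of $\R$ and a smooth function $f$, put
\begin{align*}
A_a(x,y)&=(a(x),y), & X_f(x,y)&=(x+f(y),y),\\
B_a(x,y)&=(x,a(y)), & Y_f(x,y)&=(x,y+f(x)).
\end{align*}
A number as the subscript of $A$ or $B$ means multiplication by that number.
Let $X(x,y)=(x+y,y)$ and $Y(x,y)=(x,y+x)$ be the linear shears.

Fix diffeomorphisms $\alpha,\beta$ of $\R$, supported in $[-3,3]$, with
\[
\alpha(x)=x/2,\qquad\beta(x)=x+1\qquad\text{for }|x|\le1 .
\]

\begin{definition}
The set $E$ of {\bf elementary maps} consists of
\[
A_2,\ B_2,\ X,\ Y,\ A_\alpha,\ B_\alpha,\ A_\beta,\ B_\beta
\]
and their inverses. Let $\cE$ be the group they generate, $\cE_c$ its normal
subgroup of compactly supported elements, and $\cN=[\cE_c,\cE_c]$.
\end{definition}

The group $\cE$ contains the halving map $s=A_{1/2}B_{1/2}$. The function
$p(y)=\beta(y)-y$ equals $1$ on $[-1,1]$ and $0$ outside $[-3,3]$, and
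\[
X_p=B_\beta^{-1}XB_\beta X^{-1}\in\cE .
\]
Taking powers and conjugating by $A_2$ and $B_2$ shows that $X_f\in\cE$ whenever
$f(y)=r\,p(y/2^l)$, with $r$ a dyadic rational and $l\geq0$ an integer. The same
holds for $Y_f$. So on any compact set, any translation by a dyadic vector agrees
with an element of $\cE$.

\subsection{Cut-offs}

\begin{assert}\label{cut}
\begin{enumerate}
\item[(i)] On any compact set, each element of $\cE$ agrees with an element of
$\cN$.
\item[(ii)] Every non-trivial normal subgroup of $\cE$ contains $\cN$. Moreover
$\cN=[\cN,\cN]$.
\end{enumerate}
\end{assert}

Part (ii) is the commutator trick of Higman 1954 and Epstein 1970.

\medskip
\begin{argument}
(i) Consider the elements of $\cE$ that agree on each compact set with some
element of $\cE_c$. They form a normal subgroup $\cE_1$ of $\cE$.

Let $a=\alpha$ or $\beta$, and let $f(y)=r\,p(y/2^l)$ with an integer $r>2^l+3$.
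The commutator $A_a\,(X_fA_a^{-1}X_f^{-1})$ is the identity where $f(y)=0$, and
also where $|x|>3+\max|f|$. So it lies in $\cE_c$. On $[-2^l,2^l]^2$ the factor in
parentheses is the identity. Since $l$ is arbitrary, $A_a\in\cE_1$.

Next, $A_{1/2}$ agrees with $A_2^lA_\alpha A_2^{-l}$ for $|x|\le2^l$, so
$A_{1/2}\in\cE_1$. Then $X=[A_2,X]\in\cE_1$. Exchanging the coordinates gives the
other generators, so $\cE_1=\cE$.

Now let $\nu\in\cE_c$ agree with $e\in\cE$ on a compact set $\Omega$. Choose
$\tau\in\cE_c$ that agrees on $\supp\nu$ with a dyadic translation carrying
$\supp\nu$ off $\Omega$. Then $[\nu,\tau]\in\cN$ agrees with $e$ on $\Omega$.

(ii) Let $\nu_1,\nu_2\in\cE_c$, and let $\Omega$ be the union of their supports.
A non-trivial element of the normal subgroup moves some open set off itself.
Halvings and dyadic translations carry $\Omega$ into that open set. So some
conjugate $\gamma$ of that element moves $\Omega$ off itself. Then
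$[\nu_1,\nu_2]=[[\nu_1,\gamma],\nu_2]$ lies in the normal subgroup.

Finally, $\cN$ is not abelian, since by (i) it has elements equal to $X$ and to
$Y$ near the origin. So $[\cN,\cN]$ is a non-trivial normal subgroup of $\cE$, and
it contains $\cN$.
\end{argument}

\subsection{The baker's map}

Let $I=[-1,1]^2$ and $J=[-4,4]^2$. For $i=0,1$ put
\[
\phi_i(x,y)=\Bigl(\frac{x+5i}8,\,y\Bigr),\qquad
\psi_i(x,y)=\Bigl(x,\,\frac{y+5i}8\Bigr).
\]
These maps send $I$ into $I$, and $\phi_0(I)$ is disjoint from $\phi_1(I)$. Each
$\phi_i$ commutes with each $\psi_j$. On $I$, $\phi_i$ agrees with
$\varphi_i:=A_{1/8}X_p^{5i}\in\cE$.

The function $q(x)=5p(x/8)-5p(x)$ equals $0$ on $[-1,1]$ and $5$ on $[4,6]$.
Define the baker's map
\[
\Theta=B_{1/8}\,X_q^{-1}\,Y_q\,A_8\in\cE .
\]
For $(x,y)\in I$, its four factors carry $\phi_i(x,y)$ successively to
$(x+5i,y)$, $(x+5i,y+5i)$, $(x,y+5i)$ and $\psi_i(x,y)$. Thus
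\begin{equation}\label{eq:baker}
\Theta\phi_i=\psi_i\qquad\text{on } I .
\end{equation}
So $\Theta$ moves one digit of an address from the $x$ coordinate to the $y$
coordinate, as the baker's map does in the group $2V$ of Brin 2004.

\subsection{The group}

For $e\in\cE$ write $e^{(k)}=s^kes^{-k}$. This is $e$ reduced by the factor $2^k$.

\begin{definition}
For each $e$ in the finite set
\[
E\ \cup\ \{e^{(2)}:e\in E\}\ \cup\ \{s,\varphi_0,\varphi_1,\Theta\}
\]
choose $\widehat e\in\cN$ equal to $e$ on $J$. Choose also $\nu_0\in\cN$,
$\nu_0\ne1$, supported in $I$. Let $S$ consist of $\nu_0$ and the $\widehat e$,
and let $H\subset\cN$ be the group generated by $S$.
\end{definition}

These choices are possible by Assertion~\ref{cut} and the invariance of $\cN$
under conjugation by $s$. They have the following consequence:
\begin{equation}\label{eq:avail}
\text{for $e\in E$ and $k\ge2$, some element of $H$ equals $e^{(k)}$ on $J$.}
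\end{equation}
For linear $e$ this holds because $e^{(k)}=e$. For $e=A_a$, with
$a=\alpha^{\pm1}$ or $\beta^{\pm1}$, the map $e^{(2)}$ is supported in the strip
$|x|\le1$, where $\alpha$ halves $x$. So
$e^{(k)}=A_\alpha^{k-2}e^{(2)}A_\alpha^{2-k}$. Every factor preserves $J$ and may
be replaced there by its cut-off. The case $e=B_a$ is symmetric.

\begin{assert}\label{shrink}
For each $\nu\in\cN$, $\;\nu^{(k)}\in[H,H]$ for all sufficiently large $k$.
\end{assert}

\begin{argument}
Let $\cN_1$ be the subgroup of those $\nu\in\cN$ with $\nu^{(k)}\in H$ for all
large $k$. It contains $\nu_0$, because
$\nu_0^{(k)}=\widehat s^{\,k}\nu_0\widehat s^{\,-k}$.

Let $\nu\in\cN_1$ and $e\in E$. For large $k$, $\nu^{(k)}$ is supported in $J$.
With $h\in H$ given by (\ref{eq:avail}), we get
$(e\nu e^{-1})^{(k)}=h\nu^{(k)}h^{-1}\in H$. So $\cN_1$ is normal in $\cE$, and
$\cN_1=\cN$ by Assertion~\ref{cut}. To finish, write $\nu$ as a product of
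commutators of elements of $\cN$, and reduce each of those elements.
\end{argument}

Let $D$ be a closed disc about the origin that contains the supports of the
elements of $S$. For each $g\in S$ fix an expression $g=e_r\cdots e_1$ with
$e_i\in E$. Fix $k\ge2$ so large that, for all $g\in S$,
\begin{equation}\label{eq:k}
g^{(k)}\in[H,H],\qquad s^ke_i\cdots e_1(D)\subset I\quad(0\le i\le r).
\end{equation}
Choose $\sigma\in\cN$ equal to $s^k$ on $D$. Then $\sigma g\sigma^{-1}=g^{(k)}$
for $g\in H$. The group $K=\sigma H\sigma^{-1}$ lies in $[H,H]$ and is supported
in $D'=s^kD\subset I$.

\subsection{Parallel action}

\begin{assert}\label{parallel}
$(H,\sigma)$ is a copier, with $N=2^n$ and $L_N=O(n)$.
\end{assert}

\begin{argument}
For an address $w\in\{0,1\}^n$ put
\[
\phi_w=\phi_{w_1}\cdots\phi_{w_n},\qquad
\psi_w=\psi_{w_n}\cdots\psi_{w_1},\qquad
u_w=\widehat\varphi_{w_1}\cdots\widehat\varphi_{w_n}\in H .
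\]
Then $\phi_w(x,y)=(8^{-n}x+x_w,\,y)$ and $\psi_w(x,y)=(x,\,8^{-n}y+y_w)$ for some
constants $x_w,y_w$, and $u_w=\phi_w$ on $I$. The $2^n$ strips $\phi_w(I)$ are
disjoint. The group $K_w=u_wKu_w^{-1}$ is supported in $\phi_w(D')$, so these
groups commute with one another. Repeated use of (\ref{eq:baker}) gives
\begin{equation}\label{eq:bakern}
\widehat\Theta^{\,n}\phi_w=\psi_w\qquad\text{on } I .
\end{equation}

I claim that for each $e\in E$ there is $h_e\in H$, of word length $O(n)$, such
that
\begin{equation}\label{eq:par}
h_e\phi_w(z)=\phi_w(e^{(k)}z)
\qquad\text{for all $w$, whenever $z\in I$ and $e^{(k)}z\in I$.}
\end{equation}
There are three cases.
\begin{enumerate}
\item $e$ has the form $B_a$, including $B_2^{\pm1}$. Then $e^{(k)}$ commutes with
$\phi_w$. Take $h_e$ from (\ref{eq:avail}). It does not depend on $n$.

\item $e=X^{\pm1}$. Take
$h_e=(\widehat{B_2})^{3n}\,\widehat e\;(\widehat{B_{1/2}})^{3n}$. It acts on a
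point of $I$ by
\[
(x,y)\mapsto(x,8^{-n}y)\mapsto(x\pm8^{-n}y,\,8^{-n}y)\mapsto(x\pm8^{-n}y,\,y).
\]
All intermediate points lie in $J$, where the cut-offs are exact. The form of
$\phi_w$ now gives (\ref{eq:par}).

\item $e$ has the form $A_a$ or $Y^{\pm1}$. Cases 1 and 2, with the coordinates
exchanged, give $h'\in H$ of length $O(n)$ with
$h'\psi_w(z)=\psi_w(e^{(k)}z)$. By (\ref{eq:bakern}), we may take
$h_e=\widehat\Theta^{\,-n}h'\,\widehat\Theta^{\,n}$.
\end{enumerate}

For $g=e_r\cdots e_1\in S$ put $d_g=h_{e_r}\cdots h_{e_1}$. Its length is $O(n)$.
For $z\in D'$, condition (\ref{eq:k}) permits (\ref{eq:par}) at every step. Hence
\[
d_g\phi_w(z)=\phi_w(g^{(k)}z)=g_w\phi_w(z),
\qquad\text{where } g_w=u_wg^{(k)}u_w^{-1}.
\]
So $g_w^{-1}d_g$ is the identity on $\phi_w(D')$, and it commutes with $K_w$.
\end{argument}

\section{Covariance in every higher dimension}\label{sec:all}

\subsection{The witness}

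It remains to supply $c,t,h$ for Assertion~\ref{lost}. I use the flattening of
the affine group due to Muller and Tsuboi (see Tsuboi 1984).

Let $O$ be the disc of radius $1/2$ about $(3,0)$, with radial coordinate $r$.
Choose a diffeomorphism $r\mapsto v$ from $(1/8,1/4)$ onto $\R$ such that
$|v|=\exp\exp(1/\varrho)$ near each end, where $\varrho$ is the distance to that
end. Near the ends,
\[
v\,\partial_v=-\varrho^2e^{-1/\varrho}\,\partial_\varrho,\qquad
\partial_v=-v^{-1}\varrho^2e^{-1/\varrho}\,\partial_\varrho .
\]
Both radial fields vanish to infinite order at the ends, so they extend by zero
to smooth fields on the plane. Their flows contain the maps $c:v\mapsto v+1$ and
$t:v\mapsto2v$. These are supported in $O$, with $c\ne1$ and $tct^{-1}=c^2$.

The group $H^\flat\subset K$ is supported in $I$, which is disjoint from $O$. The
element $h=\widehat s$ carries $O$ to the disc of radius $1/4$ about $(3/2,0)$,
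which is also disjoint from $O$. So (\ref{eq:ct}) holds. By
Assertions~\ref{lost} and~\ref{parallel}, every uniform flex of the finitely
generated group
\[
\Gamma=\langle S,\sigma,c,t\rangle
\]
loses $c$.

\subsection{The main result}

I now prove Assertion~\ref{main}.

\medskip
\begin{argument}
(a) By Smale 1959, every compactly supported diffeomorphism of the plane lies in
$G(\R^2)$. So $\Gamma\subset G(\R^2)$. For $d\ge3$, let $\Gamma$ act on the first
factor of $\R^2\times \mathbb S^{d-2}$. This manifold is an open tubular
neighborhood of a round sphere in $\R^d$. The supports and isotopies remain
compact, so $\Gamma\subset G(\R^d)$. A coordinate ball then places $\Gamma$ in
$G(M)$. Since $c\neq1$ is always lost, $\Gamma$ is not MF.

(b) Write $\delta_F$ for the maximum in (\ref{eq:main}). There are a finite set
$F\subset\Gamma$ and a number $\delta_0>0$ such that $\delta_F<\delta_0$ implies
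$\|\rho(c)-1\|\le1$, for every $V$ and $\rho$. Otherwise, exhausting $\Gamma$ by
finite sets would produce a uniform flex that does not lose $c$.

The group $G(M)$ is simple (Thurston 1974a; see Banyaga 1997). So $g$ is a finite
product of conjugates of $c^{\pm1}$. Enlarge $F$ to contain $1$ and all the
letters, inverse letters and initial segments of this product and of the relation
$tct^{-1}=c^2$. Put $U=\rho(c)$. The triangle inequality gives constants
$C_1,C_2$, independent of $V$ and $\rho$, with
\[
\|U^2-1\|\le\|U-1\|+C_1\delta_F,\qquad
\|\rho(g)-1\|\le C_2\bigl(\|U-1\|+\delta_F\bigr).
\]
If $\delta_F<\delta_0$, then $\|U^2-1\|\ge\sqrt3\,\|U-1\|$ by (\ref{eq:root3}).
So $\|U-1\|\le C_1\delta_F/(\sqrt3-1)$, and (\ref{eq:main}) follows. If
$\delta_F\ge\delta_0$, then (\ref{eq:main}) holds for any $C\ge2/\delta_0$.

(c) Apply (b) to $\Ad\rho$, acting on $\operatorname{End}V$ with the
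Hilbert--Schmidt norm, and use
\[
\|\Ad U-\Ad U'\|\le2\min_{|z|=1}\|U-zU'\|,\qquad
\min_{|z|=1}\|U-z\|\le\|\Ad U-1\| .
\]
The second inequality holds because $\|\Ad U-1\|$ is the diameter of the spectrum
of $U$.
\end{argument}

\subsection{Restricted covariance}

The same group obstructs several smaller covariance groups.

\begin{assert}
Each of the following groups contains the non-MF group $\Gamma$:
\begin{enumerate}
\item the volume-preserving diffeomorphisms of $\R^d$, for $d\ge3$;
\item the canonical transformations of $\R^{2d}$, for $d\ge2$;
\item the compactly supported contact transformations of any contact manifold of
dimension at least $3$.
\end{enumerate}
In cases 1 and 2 no condition is placed on supports.
\end{assert}

\begin{argument}
For 1, let $g$ act on $\R^2\times\R$ by
$(z,\tau)\mapsto(gz,\tau/\det Dg(z))$, and trivially on any further coordinates.
For 2, lift $\Gamma\subset G(\R^d)$ to the cotangent bundle.

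For 3, let the dimension be $2d-1$. Lift $\Gamma$ to the cosphere bundle of
$\R^d$, which is contactomorphic to the space of $1$-jets of functions on
$\mathbb S^{d-1}$. The lifted group is supported in one compact set. A dilation of
the fibers of the jet space brings that set as close as we please to the zero
section. Every Darboux ball contains a Legendrian sphere, and a neighborhood of
that sphere is contactomorphic to a neighborhood of the zero section (see Geiges
2008).
\end{argument}

\section{Discussion}

\subsection{The limit that does exist}\label{sub:strong}

For comparison, here is the standard state-by-state limit. Let $\pi$ be the
unitary action of $G(M)$ on square-integrable half-densities, and let $\Pi_n$ be
finite-rank projections increasing to $1$. Put $R_n=\Pi_n\pi(g)\Pi_n$. On the
range of $\Pi_n$ write $R_n=\rho_n(g)|R_n|$, with $\rho_n(g)$ unitary. Then
$R_n\to\pi(g)$ and $|R_n|\to1$ strongly, so $\rho_n(g)\Pi_n\to\pi(g)$ strongly.
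Passing to exterior algebras preserves strong convergence of contractions. So
this limit exists at every fermionic level of Finkelstein's construction.

For $g\ne1$ we have $\|\pi(g)-1\|\ge\sqrt2$, since $g$ moves a small ball off
itself. By (\ref{eq:main}), any sequence of finite unitary matrices that converges
to $\pi$ in this sense has
\[
\liminf_n\ \max_{a,b\in F}\|\rho_n(ab)-\rho_n(a)\rho_n(b)\|\ \ge\ \sqrt2/C .
\]
At every large cut-off, then, some state violates one of finitely many fixed
composition laws by a fixed amount. Adding dimensions or levels of fermions does
not lower this bound.

\subsection{Scope}

The constant $C$ comes from compactness arguments, and I have not estimated it.

The proof needs a positive Hermitian form, such as the one Finkelstein puts on
his multivectors. It does not cover the groups of indefinite signature that he
also considers. Nor does it treat errors averaged over all states with the
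normalized trace.

The construction needs two coordinates, one to store the address of a copy while
the other is acted on. It also shrinks supports. It therefore does not decide the
question for the circle, or for volume-preserving diffeomorphisms of compact
support in dimension three or more.

\section{Appendix: Ultraproducts}

Fix a non-principal ultrafilter $\omega$ on the positive integers. The
{\bf ultraproduct} of Hilbert spaces $V_n$ is the Hilbert space of bounded
sequences $[\xi_n]$, with $\xi_n\in V_n$ and norm $\lim_\omega\|\xi_n\|$, modulo
those of norm zero.

A bounded sequence of operators acts on it termwise, and this action respects
sums, products, adjoints and the continuous functional calculus. In particular, a
uniform flex, or a sequence of unitary representations, defines an exact unitary
representation $\pi(g)[\xi_n]=[\rho_n(g)\xi_n]$.

If a bounded sequence of Hermitian matrices $A_n$ defines a positive operator,
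then $A_n\ge-\epsilon_n$ with $\lim_\omega\epsilon_n=0$. To see this, evaluate the
operator on a sequence of lowest unit eigenvectors. This is how (\ref{eq:crude})
and (\ref{eq:smooth}) pass to the matrices in Assertion~\ref{fix}.

\section*{References}
\begin{list}{}{\leftmargin=1.5em \itemindent=-1.5em \itemsep=0pt}
\item Bader, U., C. Rosendal and R. Sauer 2014. On the cohomology of weakly almost
periodic group representations. arXiv:1302.1392.
\item Banyaga, A. 1997. {\em The Structure of Classical Diffeomorphism Groups.}
Kluwer.
\item Bordemann, M., E. Meinrenken and M. Schlichenmaier 1994. Toeplitz
quantization of K\"ahler manifolds and $gl(N)$, $N\to\infty$ limits.
{\em Commun. Math. Phys.} 165.
\item Brin, M. G. 2004. Higher dimensional Thompson groups. {\em Geom. Dedicata}
108.
\item Charles, L. and L. Polterovich 2020. Asymptotic representations of
Hamiltonian diffeomorphisms and quantization. arXiv:2009.05856.
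\item Eckhardt, C. 2026. Preprint, cited as [Eck26] and discussed in the appendix
to Sauer and Schesler 2026.
\item Epstein, D. B. A. 1970. The simplicity of certain groups of homeomorphisms.
{\em Compositio Math.} 22.
\item Finkelstein, D. R. 2006. Homotopy approach to quantum gravity. arXiv
preprint, August 2006.
\item Geiges, H. 2008. {\em An Introduction to Contact Topology.} Cambridge.
\item Hanada, M., H. Kawai and Y. Kimura 2005. Describing curved spaces by
matrices. arXiv:hep-th/0508211.
\item Higman, G. 1954. On infinite simple permutation groups. {\em Publ. Math.
Debrecen} 3.
\item Sauer, R. and E. Schesler 2026. Higher Brin--Thompson groups are Kazhdan.
With an appendix by F. Fournier-Facio. arXiv:2610.09524.
\item Segal, I. E. 1951. A class of operator algebras which are determined by
groups. {\em Duke Math. J.} 18.
\item Shalom, Y. 2000. Rigidity of commensurators and irreducible lattices.
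{\em Invent. Math.} 141.
\item Smale, S. 1959. Diffeomorphisms of the 2-sphere. {\em Proc. Amer. Math.
Soc.} 10.
\item Thom, A. 2026. A conditional construction of a nonhyperlinear group and the
centralizer problem. arXiv:2609.27795.
\item Thurston, W. 1974a. Foliations and groups of diffeomorphisms. {\em Bull.
Amer. Math. Soc.} 80.
\item Thurston, W. 1974b. A generalization of the Reeb stability theorem.
{\em Topology} 13.
\item Tsuboi, T. 1984. $\Gamma_1$-structures avec une seule feuille.
{\em Ast\'erisque} 116.
\end{list}

\end{document}
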